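# Isometries of arbitrary symmetric quasi-Banach operator spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the surjective linear isometries between complex symmetric quasi-Banach spaces over semifinite von Neumann algebras that are atomless, or atomic with atoms of equal trace. Outside the Hilbert space case, every such isometry is the product of a unitary, a central weight and a Jordan $*$-isomorphism. We assume no local convexity, order continuity, Fatou property, $\sigma$-finiteness or positivity. Unless the space is of $L^p$ type, the weight is constant and the Jordan isomorphism scales the trace. This determines the isometries of quasi-Banach operator ideals and of all Lorentz spaces $L^{p,q}$ with $q\neq p$. It also answers the isometric form of Mityagin's question for quasi-Banach spaces.

## 1. Introduction

Scalars are complex, and "isometry" means surjective linear isometry. Throughout, $(\mathcal M,\tau)$ and $(\mathcal N,\nu)$ are von Neumann algebras with faithful normal semifinite traces. Each is assumed to be either atomless, or atomic with all minimal projections of trace $1$. Without this standard restriction the classification fails even for normed spaces [HS].

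Let $S(\mathcal M,\tau)$ be the algebra of $\tau$-measurable operators, and let $\mu(x)$ be the singular value function of $x$. A *symmetric quasi-Banach space* is a nonzero subspace $E\subset S(\mathcal M,\tau)$ with a complete quasi-norm such that $x\in E$ and $\mu(y)\le\mu(x)$ imply $y\in E$ and $\|y\|_E\le\|x\|_E$.

### Previous results

The problem of describing the isometries of symmetric operator spaces dates from the 1980s; see [CMS] and the introductions of [HS, F1].

For **normed** spaces, the classical results concern function spaces (Zaidenberg [Za]), sequence spaces (Arazy [Ar]), operator ideals (Sourour [So], Aminov–Chilin [AC]) and noncommutative $L^p$ (Yeadon [Ye]). The best general results are these:

- Huang and Sukochev [HS] solved the problem for order continuous norms.
- Fang, Guo, Huang and Sukochev [F1] solved it for strongly symmetric norms with the Fatou property over $\sigma$-finite algebras.

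Real Banach spaces are treated in [KR, GH].

The methods of [HS, F1] rely on duality, and a quasi-Banach space may have no nonzero continuous functional. For **quasi-normed** spaces, the known results cover particular classes:

- $L^p$ with $p<1$ [La, Sh];
- order-preserving isometries for strictly log-monotone quasi-norms [HSZ];
- positive isometries of certain Marcinkiewicz spaces, and all isometries of certain normable spaces (including $L^{p,\infty}$, $p>1$) and of certain Marcinkiewicz sequence spaces and ideals (including weak $\ell^p$ and weak Schatten classes) [F2];
- $L^{p,\infty}$ with $p\le1$, by Wang and Luo [WL].

To our knowledge, no general quasi-Banach theorem was known, even for function spaces on $(0,1)$.

### New results

A quasi-norm may be discontinuous, so we use its lower semicontinuous envelope
$$Q(x)=Q_E(x)=\lim_{r\downarrow0}\ \inf_{\|z\|_E\le r}\|x+z\|_E .$$
For a norm or a $p$-norm, $Q=\|\cdot\|_E$. Call $E$ **Euclidean** if $E=L^2(\mathcal M,\tau)$ and $Q$ is a multiple of $\|\cdot\|_2$. In particular, a space that differs from $L^2$ as a set is not Euclidean.

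Let $E$ and $F$ be symmetric quasi-Banach spaces over $(\mathcal M,\tau)$ and $(\mathcal N,\nu)$.

**Theorem A.** *Suppose that $E$ is not Euclidean, and let $T:E\to F$ be an isometry. There are a unitary $u\in\mathcal N$, a positive injective self-adjoint operator $w$ affiliated with the centre of $\mathcal N$, and a Jordan $*$-isomorphism $J:\mathcal M\to\mathcal N$ such that*
$$T(x)=u\,w\,J(x)\qquad\text{for all }x\in E.$$
*The triple $(u,w,J)$ is unique.*

The product is taken in the algebra of locally measurable operators. The map $J$ extends canonically to such operators, since it is the direct sum of a $*$-isomorphism and a $*$-anti-isomorphism [K1]. For commutative algebras, the theorem says that $T$ is a weighted composition.

The exception has to be phrased using $Q$. For example, give $\ell^2$ the quasi-norm that equals $\|x\|_2$ on finitely supported sequences and $2\|x\|_2$ on all others. Every rotation of the first two coordinates is then an isometry.

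**Theorem B.** *Suppose that $E$ is not Euclidean, and let $H$ be a bounded operator on $E$. Then $e^{itH}$ is an isometry for every real $t$ if and only if $Hx=ax+xb$ for some self-adjoint $a,b\in\mathcal M$.*

Let $\mathcal F$ be the ideal of bounded operators with support of finite trace, and let $\mathcal M_0$ be its norm closure. Say that $E$ is of **Lebesgue type** if, as a set, it equals $\mathcal M$, $\mathcal M_0$, or $L^p(\mathcal M,\tau)$ for some $0<p<\infty$.

**Theorem C.** *In Theorem A, suppose that $\mathcal M$ is atomic, or that $\mathcal M$ is a factor, or that $E$ is not of Lebesgue type. Then there are constants $a,\kappa>0$ such that*
$$T(x)=a\,u\,J(x),\qquad \nu\circ J=\kappa\tau .$$
*Thus $\mu_t(Tx)=a\mu_{t/\kappa}(x)$. In the atomic case $\kappa=1$.*

Even for Banach spaces, these theorems remove the order continuity assumed in [HS], and the Fatou property, strong symmetry and $\sigma$-finiteness assumed in [F1]. Applications are given in Section 7.

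### Method

Wang and Luo [WL] avoid duality by two devices. They obtain isometric invariants by perturbing a vector over a ball. They also transport the circle $x(q_1+e^{i\theta}q_2)$ of an orthogonal splitting through the isometry, and read algebraic identities from Fourier coefficients in $\theta$. Their calculations use the explicit weak $L^p$ quasi-norm.

Our $Q$, a limit of infima over balls, resembles their perturbation invariant. We apply a similar circle argument to generators of isometry groups rather than to vectors, so that no formula for the quasi-norm is needed. The top Fourier coefficient is an off-diagonal block of the generator. If some such block is nonzero, we build rotations from it and conclude that $E$ is Euclidean. If all of them vanish, the generator induces a derivation of $\mathcal M$.

The use of hermitian operators to study isometries goes back to Lumer [Lu]. For Banach spaces, the link between off-diagonal coefficients and Hilbert structure appears in [KW, So, Ar, HS]. The Banach space prototype of Theorem C is due to Zaidenberg and to Kalton and Randrianantoanina; see [KR, F1].

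## 2. Preliminaries

We use the standard theory of measurable operators [DPS]. Write $r(x)$ for the right support of $x$, and put $L_ax=ax$ and $R_bx=xb$. Call $x\in\mathcal F$ *simple* if $|x|$ has finite spectrum.

We have $\mathcal F\subset E$, $\|x^*\|_E=\|x\|_E$, and $\|axb\|_E\le\|a\|_\infty\|b\|_\infty\|x\|_E$. Put $\varphi(t)=\|e\|_E$, where $e$ is a projection of trace $t\in(0,\infty)$. Then $\varphi$ is nondecreasing and $\varphi(2t)\le2K\varphi(t)$, where $K$ is the quasi-triangle constant.

Convergence in $E$ implies convergence in measure. If $\inf\varphi>0$, as always happens in the atomic case, then $(\inf\varphi)\|x\|_\infty\le\|x\|_E$.

A partial isometry in $\mathcal F$ extends to a unitary. In an atomless algebra, a positive element of $\mathcal F$ can be split into orthogonal positive pieces whose supports have prescribed traces. It also has an equimeasurable positive copy under any projection whose trace is at least that of its support.

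The functional $Q$ satisfies
$$Q(x)=\min\{\liminf\|x_n\|_E:\ x_n\to x\}.$$
It is homogeneous and lower semicontinuous, and every isometry preserves it. Moreover,
$$K^{-1}\|x\|_E\le Q(x)\le\|x\|_E,\qquad Q(axb)\le\|a\|_\infty\|b\|_\infty Q(x).$$
In particular $Q(x)=Q(|x|)$.

**Lemma 1.** *Let $s,s'$ be positive simple elements with $\mu(s)=\mu(s')$. Put $g=1-r(s)\vee r(s')$, and let $y\in gEg$. Then $Q(s+y)=Q(s'+y)$. In particular, for simple $x$ the value $Q(x)$ depends only on $\mu(x)$.*

*Proof.* Write the spectral decompositions as $s=\sum_j\lambda_je_j$ and $s'=\sum_j\lambda_je_j'$, with $\lambda_j>0$ and $\tau(e_j)=\tau(e'_j)$. Choose $d_n\to0$ in $E$ with $\|s+y+d_n\|_E\to Q(s+y)$.

There are projections $e_{j,n}\le e_j$ and $e'_{j,n}\le e'_j$ of equal trace such that
$$\|e'_j-e'_{j,n}\|_E\to0,\qquad \|d_ne_{j,n}\|_\infty+\|e_{j,n}d_n\|_\infty\to0 .$$
If $\inf\varphi>0$, take $e_{j,n}=e_j$ and $e'_{j,n}=e'_j$. Otherwise $\mathcal M$ is atomless and $\varphi(0+)=0$. Convergence in measure then gives projections $f_n$ with $\tau(1-f_n)\to0$ and $\|d_nf_n\|_\infty+\|f_nd_n\|_\infty\to0$. Take $e_{j,n}=e_j\wedge f_n$ and any $e'_{j,n}\le e'_j$ of the same trace.

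Put $q_n=\sum_je_{j,n}$, $s_n=\sum_j\lambda_je_{j,n}$ and $s_n'=\sum_j\lambda_je'_{j,n}$. Also put
$$a_n=s_n+q_nd_nq_n,\qquad b_n=q_nd_ng,\qquad c_n=gd_nq_n .$$
For large $n$, the $a_n$ are invertible in $q_n\mathcal Mq_n$, with uniformly bounded inverses. Relative to the projections $q_n$ and $g$,
$$\begin{pmatrix}s_na_n^{-1}&0\\-c_na_n^{-1}&g\end{pmatrix}
\begin{pmatrix}a_n&b_n\\c_n&y+gd_ng\end{pmatrix}
\begin{pmatrix}q_n&-a_n^{-1}b_n\\0&g\end{pmatrix}
=\begin{pmatrix}s_n&0\\0&y_n\end{pmatrix},$$
where $y_n=y+gd_ng-c_na_n^{-1}b_n\to y$ in $E$.

The middle factor is a compression of $s+y+d_n$, and the outer factors have operator norm at most $1+o(1)$. Therefore
$$\|s_n'+y_n\|_E=\|s_n+y_n\|_E\le(1+o(1))\|s+y+d_n\|_E .$$
Since $s'_n+y_n\to s'+y$, we obtain $Q(s'+y)\le Q(s+y)$. Now exchange $s$ and $s'$. ∎

**Lemma 2.** *Let $0<p<\infty$ and $c_1,c_2>0$. If $c_1\|x\|_p\le Q(x)\le c_2\|x\|_p$ for all simple $x$, then $E=L^p(\mathcal M,\tau)$ and these inequalities hold on $E$.*

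*Proof.* By spectral calculus and semifiniteness, $\|x\|_p$ is the supremum of $\|xb\|_p$ over the contractions $b\in\mathcal M$ for which $xb$ is simple. This gives the lower bound on all of $E$.

If $x=v|x|\in L^p$, choose simple elements $x_n=vf_n(|x|)$ converging to $x$ in $L^p$. Their differences are simple, so $(x_n)$ is Cauchy in $E$. Its limit is $x$, by convergence in measure. Lower semicontinuity gives the upper bound. ∎

## 3. Hermitian operators without convexity

By the Aoki–Rolewicz theorem, $E$ has an equivalent $\gamma$-norm for some $0<\gamma\le1$. In this section $\|\cdot\|$ denotes the corresponding operator quasi-norm on the algebra $\mathcal B(E)$ of bounded operators. It is complete and submultiplicative, and $\|\cdot\|^\gamma$ is subadditive.

Put $\rho(A)=\lim\|A^n\|^{1/n}$. Substituting $A$ into Taylor series defines a continuous homomorphism on the algebra of holomorphic functions on any disc $|\zeta|<R$ with $R>\rho(A)$.

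We use Żelazko's theorem [Ze]: *in a commutative unital complete $\gamma$-normed complex algebra, characters are continuous and $\rho(A)=\max_\chi|\chi(A)|$, where $\chi$ runs over the characters.*

Let $G$ be the group of invertible operators that preserve $Q$. It is bounded. It is also closed: if $g_n\in G$ and $g_n\to g$, then $(g_n^{-1})$ is Cauchy, so $g$ is invertible, and lower semicontinuity gives $Q(g^{\pm1}x)\le Q(x)$. Define
$$\mathfrak h=\{H\in\mathcal B(E):e^{itH}\in G\text{ for all }t\in\mathbb R\},\qquad \mathfrak g=\mathfrak g_E=\mathfrak h+i\mathfrak h .$$

Let $H\in\mathfrak h$, and let $\chi$ be a character of the closed unital algebra generated by $H$. The function $e^{it\chi(H)}$ is bounded in $t$, so $\chi(H)$ is real. Hence, for entire $f$,
$$\rho(f(H))\le\max\{|f(s)|:\ s\in\mathbb R,\ |s|\le\rho(H)\}.\tag{1}$$

Part (b) of the next lemma replaces Sinclair's Banach algebra identity $\|H\|=\rho(H)$ [Si].

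**Lemma 3.**

(a) *$\mathfrak h$ is a closed real subspace, and $i[H,H']\in\mathfrak h$ for $H,H'\in\mathfrak h$.*

(b) *There is a constant $C$ with $\|H\|\le C\rho(H)$ for all $H\in\mathfrak h$.*

(c) *$\mathfrak h\cap i\mathfrak h=\{0\}$.*

*Proof.* (a) The set $\mathfrak h$ is closed because $G$ is closed and $\exp$ is continuous. If $g_n\in G$ and $n(g_n-1)\to Z$, then $g_n^n=\exp(n\log g_n)\to e^Z$, so $e^Z\in G$. Apply this to
$$g_n=e^{itH/n}e^{itH'/n}\quad\text{and}\quad g_n=e^{itH/\sqrt n}e^{iH'/\sqrt n}e^{-itH/\sqrt n}e^{-iH'/\sqrt n}.$$
The corresponding limits are $Z=it(H+H')$ and $Z=-t[H,H']$.

(b) By scaling, it suffices to bound $\|H\|$ uniformly over $H\in\mathfrak h$ with $\rho(H)\le1/10$. Put $U=e^{iH}$, and fix an integer $m>1/\gamma$. For smooth $2\pi$-periodic $f$, define
$$\Pi(f)=\sum_{k\in\mathbb Z}\hat f(k)U^k.$$
Since $G$ is bounded, $\|\Pi(f)\|\le C_1\|f\|_{C^m}$ with $C_1$ independent of $H$. The map $\Pi$ is a unital homomorphism.

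Let $\omega(s)=1-e^{is}$. By (1), $\rho(1-U)\le1/10$. Fix a smooth periodic $\eta$ that equals $1$ where $|\omega|\le1/4$ and vanishes where $|\omega|\ge1/2$. Then $\|(1-\eta)\omega^{-n}\|_{C^m}=O(n^m4^n)$, so
$$\Pi(1-\eta)=\Pi\big((1-\eta)\omega^{-n}\big)(1-U)^n\longrightarrow0 .$$
Thus $\Pi(\eta)=1$.

The series $f_0=-\sum_{n\ge1}\eta\,\omega^n/n$ converges with all its derivatives, and $f_0$ does not depend on $H$. Since $-\sum_{n\ge1}(1-e^{i\zeta})^n/n=i\zeta$ uniformly for $|\zeta|\le1/5$, we have
$$\Pi(f_0)=-\sum_{n\ge1}(1-U)^n/n=iH.$$
Hence $\|H\|\le C_1\|f_0\|_{C^m}$.

(c) If $H$ and $iH$ both lie in $\mathfrak h$, then every $\chi(H)$ is zero. So $\rho(H)=0$, and (b) applies. ∎

Consequently $\mathfrak g$ is a complex Lie algebra, invariant under conjugation by $G$. The formula $(H+iH')^\dagger=H-iH'$ defines a conjugate-linear involution on it, with
$$[A,B]^\dagger=[B^\dagger,A^\dagger].$$
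It contains every $L_a$ and $R_a$, and $L_a^\dagger=L_{a^*}$, $R_a^\dagger=R_{a^*}$.

**Lemma 4 (rotations).** *Let $P_0,P_1\in\mathcal B(E)$ be idempotents with $P_0P_1=P_1P_0=0$. Suppose $X\in\mathfrak g$ satisfies $X=P_1XP_0$ and $X^\dagger=P_0X^\dagger P_1$. For every $x\in X(E)$ there is $y\in P_0E$ such that*
$$Q(ax+by+z)=Q\big(\sqrt{a^2+b^2}\,x+z\big)$$
*for all $a,b\in\mathbb R$ and $z\in\ker P_0\cap\ker P_1$.*

*Proof.* Let $H=X+X^\dagger\in\mathfrak h$. Rescale $X$ so that $\rho(H)\le1$. Put
$$S=[X,X^\dagger],\qquad X_k=(XX^\dagger)^kX,\qquad Y_k=(X^\dagger X)^kX^\dagger.$$
Then $S^\dagger=S$. Since $X^2=(X^\dagger)^2=0$, we have $[S,X_k]=2X_{k+1}$ and $[Y_k,S]=2Y_{k+1}$. By induction, $X_k\in\mathfrak g$ and $X_k^\dagger=Y_k$. Therefore $H^{2k+1}=X_k+Y_k\in\mathfrak h$.

By Lemma 3(b) and (1), $\|f(H)\|\le C\max_{[-1,1]}|f|$ for every real odd polynomial $f$. So $f\mapsto f(H)\in\mathfrak h$ extends continuously to all real odd continuous functions on $[-1,1]$. The extension satisfies
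$$f_1(H)f_2(H)f_3(H)=(f_1f_2f_3)(H),\qquad f(H)=P_1f(H)P_0+P_0f(H)P_1 .$$

Write $x=Xv=Hv$ with $v\in P_0E$. Put
$$\psi(s)=\operatorname{sgn}(s)|s|^{1/2},\qquad \phi_n(s)=\operatorname{sgn}(s)|s|^{1/n},$$
and let $W_n=\phi_n(H)$ and $y_0=\psi(H)^2v\in P_0E$.

The sequence $(W_n)$ is bounded. Also $\phi_n(s)\psi(s)^2\to s$ and $\phi_n^2\psi\to\psi$ uniformly on $[-1,1]$. Hence $W_ny_0\to x$ and $W_n^2y_0\to y_0$. It follows that $W_nx\to y_0$, and so
$$(W_n\mp1)(x\pm y_0)\to0 .$$

For fixed $\theta\in\mathbb R$, the function $(e^{i\theta\zeta}-e^{\pm i\theta})/(\zeta\mp1)$ is entire. Thus $e^{i\theta W_n}(x\pm y_0)\to e^{\pm i\theta}(x\pm y_0)$. Moreover $W_nz=0$. With $y=iy_0$ and $\lambda\ge0$, we get
$$e^{i\theta W_n}(\lambda x+z)\longrightarrow\lambda\cos\theta\,x+\lambda\sin\theta\,y+z .$$
Because $G$ is bounded, the images of this limit under $e^{-i\theta W_n}$ converge to $\lambda x+z$. Lower semicontinuity, applied in both directions, shows that the two vectors have the same value of $Q$. ∎

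## 4. Proof of Theorem B

**Proposition 5.** *If $E$ is not Euclidean, then*
$$(1-e)\,A(exf)\,(1-f)=0$$
*for all $A\in\mathfrak g$, all $x\in E$ and all projections $e,f\in\mathcal M$.*

*Proof.* **Step 1: the top Fourier coefficient.** Take projections with $e_0e_1=f_0f_1=0$, and put
$$P_j=L_{e_j}R_{f_j},\qquad D=L_{e_1-e_0}+R_{f_1-f_0}\in\mathfrak h.$$
The space $E$ is the direct sum of the eigenspaces of $D$, with eigenvalues in $\{-2,\dots,2\}$. The eigenprojections for $2$ and $-2$ are $P_1$ and $P_0$.

For $A\in\mathfrak g$, the function $\theta\mapsto e^{i\theta D}Ae^{-i\theta D}$ is a trigonometric polynomial with values in $\mathfrak g$. Its coefficients are linear combinations of its values. The coefficient of $e^{4i\theta}$ is $P_1AP_0$, so $P_1AP_0\in\mathfrak g$.

Call a nonzero $X\in\mathfrak g$ with $X=P_1XP_0$ a *block from $(e_0,f_0)$ to $(e_1,f_1)$*. The equation $X=P_1XP_0$ is equivalent to $[D,X]=4X$. Applying $\dagger$ gives $[D,X^\dagger]=-4X^\dagger$. Thus $X^\dagger$ is a block in the opposite direction.

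If the asserted identity fails, a block exists. We show that $E$ is then Euclidean.

**Step 2: shrinking a block.** If $\mathcal M$ is atomic, call a projection *small* if it is minimal. If $\mathcal M$ is atomless, fix $0<\ell<\tau(1)$, and call a nonzero projection *small* if its trace is finite and at most $\tau(1)-\ell$.

Let $X$ be a block as above. Take $0\ne x\in X(E)$, with polar decomposition $x=v|x|$. Choose $\varepsilon>0$ and a small projection $q\le1_{[\varepsilon,\infty)}(|x|)$. Put $b=|x|^{-1}q\in f_1\mathcal Mf_1$, where the inverse is taken on this spectral subspace.

Since $XR_b=0$, we have $R_bX=[R_b,X]\in\mathfrak g$. The element $v_1=xb=vq$ is a partial isometry. By Step 1, $L_{v_1v_1^*}R_bX$ is a block from $(e_0,f_0)$ to $(v_1v_1^*,v_1^*v_1)$, and its range contains $v_1$.

Perform this operation, apply $\dagger$, and perform it again. After relabelling, we have a block from $(v_0v_0^*,q_0)$ to $(v_1v_1^*,q_1)$ with $v_1$ in its range, where both projections $q_j=v_j^*v_j$ are small. Extend the partial isometry $v_0+v_1$ to a unitary $u$. Conjugation by $L_{u^*}$ produces a block $X$ from $(q_0,q_0)$ to $(q_1,q_1)$ with $q_1$ in its range.

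For each nonzero projection $q\le q_1$, the block $L_qR_qX$ has $q$ in its range. Lemma 4 gives $y\in q_0Eq_0$, depending on $q$, such that
$$Q(aq+by+z)=Q\big(\sqrt{a^2+b^2}\,q+z\big)\tag{2}$$
whenever $a,b\ge0$ and $z\in(1-q-q_0)E(1-q-q_0)$.

**Step 3: the atomic case.** Here $q=q_1$ and $y=\lambda q_0$ for a scalar $\lambda$. Taking $a=0$, $b=1$, $z=0$ in (2) and using Lemma 1 gives $|\lambda|=1$.

By (2) and Lemma 1, two singular values $a,b$ of a simple element can be replaced by $\sqrt{a^2+b^2}$ and $0$ without changing $Q$. Repeating this gives $Q(x)=Q(q_1)\|x\|_2$ for every simple $x$. By Lemma 2, $E$ is Euclidean.

**Step 4: the atomless case.** Let $0<t\le\tau(q_1)$, and let $n\ge2$ satisfy $nt\le\ell$. Choose orthogonal projections $p_1,\dots,p_n\le1-q_0$ of trace $t$, with $p_1\le q_1$. Take $y$ as in (2) for $q=p_1$. For $a_j\ge0$ and $z=\sum_{j\ge3}a_jp_j$,
$$\begin{aligned}
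Q(a_1p_1+a_2p_2+z)&=Q(a_2p_1+a_1p_2+z)&&\text{by Lemma 1}\\
&=Q(a_2y+a_1p_2+z)&&\text{by (2)}\\
&=Q(a_2y+a_1p_1+z)&&\text{by Lemma 1}\\
&=Q\big(\sqrt{a_1^2+a_2^2}\,p_1+z\big)&&\text{by (2)}.
\end{aligned}$$
Let $\tilde\varphi(t)$ be the value of $Q$ on projections of trace $t$. Iterating, we obtain
$$Q\Big(\sum_{j=1}^na_jp_j\Big)=\Big(\sum_{j=1}^na_j^2\Big)^{1/2}\tilde\varphi(t).\tag{3}$$
By Lemma 1, the position of the $p_j$ is irrelevant. Thus for each $\ell<\tau(1)$, formula (3) holds for all sufficiently small $t$ and all orthogonal projections $p_1,\dots,p_n$ of trace $t$ with $nt\le\ell$.

Call a nonzero positive simple $x$ *rational* if $\tau(r(x))<\tau(1)$ and the spectral projections of its nonzero eigenvalues have rational traces. For such $x$, formula (3) gives
$$Q(x)/\|x\|_2=\sqrt{k!}\;\tilde\varphi(1/k!)\qquad\text{for all large }k.$$
Hence $Q(x)=c\|x\|_2$ for all rational $x$, with a single constant $c$. In particular $\varphi(0+)=0$.

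Every nonzero positive simple $x$ is therefore a limit, in both $E$ and $L^2$, of rational elements $xe_k$, where the $e_k$ are projections commuting with $x$. We have $Q(xe_k)\le Q(x)\le\liminf Q(xe_k)$, so $Q(x)=c\|x\|_2$. By Lemma 2, $E$ is Euclidean. ∎

From now on, operator quasi-norms are taken with respect to the original quasi-norms of the spaces.

**Lemma 6.** *The algebras $L(\mathcal M)$ and $R(\mathcal M)$ are each other's commutants in $\mathcal B(E)$. Also $\|L_a\|=\|R_a\|=\|a\|_\infty$.*

*Proof.* Suppose $S\in\mathcal B(E)$ commutes with $R(\mathcal M)$. For a projection $e$ of finite trace, put $c_e=S(e)$. Then $c_fe=c_e$ whenever $e\le f$.

Let $\lambda>0$ and $q=1_{(\lambda,\infty)}(|c_e|)\le e$. Then
$$\lambda\|q\|_E\le\|c_eq\|_E=\|S(q)\|_E\le\|S\|\,\|q\|_E .$$
Hence $\|c_e\|_\infty\le\|S\|$. The net $(c_e)$ therefore converges strongly to some $c\in\mathcal M$ with $ce=c_e$ and $\|c\|_\infty\le\|S\|$. It follows that $S=L_c$ on $\mathcal F$.

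For $x\in E$, we now have $(S(x)-cx)f=0$ whenever $f$ is a projection of finite trace and $xf$ is bounded. Such projections have supremum $1$. So $S=L_c$ on $E$, and $\|L_c\|=\|c\|_\infty$. Taking adjoints in $E$ gives the statements with left and right exchanged. ∎

**Proof of Theorem B.** Let $A\in\mathfrak g$, and let $e,f$ be projections. We have
$$[A,L_e]=L_{1-e}AL_e-L_eAL_{1-e},$$
and similarly for $R_f$. So $[[A,L_e],R_f]$ is a signed sum of four operators, each of which vanishes by Proposition 5. Projections span a norm dense subspace of $\mathcal M$, and hence
$$[[A,L_a],R_b]=0\qquad(a,b\in\mathcal M).$$

By Lemma 6, $[A,L_a]=L_{\delta(a)}$ for a map $\delta:\mathcal M\to\mathcal M$, and $\delta$ is a derivation. Every derivation of a von Neumann algebra is inner [K2, Sa], so $\delta(a)=ca-ac$ for some $c\in\mathcal M$. Then $A-L_c$ commutes with $L(\mathcal M)$, so it equals $R_d$ for some $d\in\mathcal M$. We have proved that
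$$\mathfrak g_E=L(\mathcal M)+R(\mathcal M)\qquad\text{if $E$ is not Euclidean.}\tag{4}$$

If every $e^{itH}$ is an isometry, then $H\in\mathfrak h$. Writing $H=L_c+R_d$, we get
$$H=\tfrac12(H+H^\dagger)=L_{\operatorname{Re}c}+R_{\operatorname{Re}d}.$$
Conversely, $x\mapsto e^{ita}xe^{itb}$ is an isometry for self-adjoint $a,b$. ∎

## 5. Proof of Theorem A

For a central projection $z$, put $\mathcal L_z=L(z\mathcal M)+R((1-z)\mathcal M)$. This is an associative subalgebra of $\mathcal B(E)$.

**Lemma 7.** *Every associative subalgebra $\mathcal A$ of $\mathcal B(E)$ contained in $L(\mathcal M)+R(\mathcal M)$ lies in some $\mathcal L_z$. The algebra $L(\mathcal M)$ is maximal among such subalgebras.*

*Proof.* If $L_aR_b=0$, then $a\mathcal Mb=0$, so $a$ and $b$ have orthogonal central supports. For $a\in\mathcal M$, let $\zeta(a)$ be the supremum of the central supports of the commutators $[a,x]$, $x\in\mathcal M$.

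Take $A=L_a+R_b$ and $A'=L_{a'}+R_{b'}$ in $\mathcal A$. Since $AA'\in L(\mathcal M)+R(\mathcal M)$, we have $[[AA',L_x],R_y]=0$. This reads
$$L_{[a,x]}R_{[y,b']}+L_{[a',x]}R_{[y,b]}=0\qquad(x,y\in\mathcal M).$$
The case $(a',b')=(a,b)$ gives $\zeta(a)\zeta(b)=0$. In the general identity, multiplication by $\zeta(a)$ therefore kills the second term and fixes the first. Hence $\zeta(a)\zeta(b')=0$.

Let $z$ be the supremum of $\zeta(a)$ over all pairs $(a,b)$ with $L_a+R_b\in\mathcal A$. For each such pair, $(1-z)a$ and $zb$ are central. Thus
$$L_a+R_b=L_{z(a+b)}+R_{(1-z)(a+b)}\in\mathcal L_z.$$

Finally, suppose $L(\mathcal M)\subset\mathcal L_z$. Then each $L_{(1-z)a}$ is a right multiplication, and so commutes with $L(\mathcal M)$. Hence $(1-z)\mathcal M$ is central, and $\mathcal L_z=L(\mathcal M)$. ∎

**Proof of Theorem A.** Since $Q_F(Tx)=Q_E(x)$, we have $T\mathfrak g_ET^{-1}=\mathfrak g_F$.

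**Step 1: $F$ is not Euclidean.** Otherwise $Q_E$ is a Hilbert norm, and so $\mathfrak g_E=\mathcal B(E)$. Since $E$ is not Euclidean, $\mathcal M\ne\mathbb C$. So there are nonzero orthogonal projections $e,e'$ of finite trace. A bounded operator taking $e$ to $e'$ then contradicts Proposition 5.

**Step 2: $T$ is a bimodule map.** By (4) and Lemma 7, $TL(\mathcal M)T^{-1}$ is maximal among the associative algebras contained in $L(\mathcal N)+R(\mathcal N)$. Hence it equals $\mathcal L_z$ for a central projection $z\in\mathcal N$. Let
$$\mathcal N_1=z\mathcal N\oplus((1-z)\mathcal N)^{\mathrm{op}}.$$
Reversing the product on a central summand changes neither the trace nor singular values. So $F$ is also a symmetric space over $\mathcal N_1$, and $\mathcal L_z=L(\mathcal N_1)$. Until Step 4, products are taken in $\mathcal N_1$.

Taking commutants gives $TR(\mathcal M)T^{-1}=R(\mathcal N_1)$. Therefore
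$$T(axb)=\pi(a)\,T(x)\,\sigma(b)\qquad(a,b\in\mathcal M,\ x\in E)\tag{5}$$
for unital algebra isomorphisms $\pi,\sigma:\mathcal M\to\mathcal N_1$. By Lemma 6 they are isometric. So they map unitaries to unitaries, and they are $*$-isomorphisms.

**Step 3: the unitary and the weight.** For a projection $e$ of finite trace, let $T(e)=u_ew_e$ be the polar decomposition. By (5), $T(e)=\pi(e)T(e)\sigma(e)$. For every nonzero projection $q\le e$,
$$\pi(q)T(e)=T(q)=T(e)\sigma(q)\ne0.$$
So the left and right supports of $T(e)$ are exactly $\pi(e)$ and $\sigma(e)$.

If $a$ is a unitary of $e\mathcal Me$, then $\pi(a)T(e)=T(e)\sigma(a)$, which gives $\sigma(a)^*w_e^2\sigma(a)=w_e^2$. Thus $w_e$ is affiliated with the centre of $\sigma(e\mathcal Me)$. For $e\le f$ we have $T(e)=T(f)\sigma(e)$, and uniqueness of the polar decomposition gives
$$u_e=u_f\sigma(e),\qquad w_e=w_f\sigma(e).$$

It follows that $(u_e)$ converges strongly to some $u$ with $u\sigma(e)=u_e$. We have $u^*u=1$, and the range of $u$ contains the range of every $\pi(e)$. So $u$ is unitary.

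Likewise, the contractions $k_e=\sigma(e)(1+w_e)^{-1}$ converge strongly to some $k$ with $k\sigma(e)=k_e$. The operator $k$ commutes with every $\sigma(e\mathcal Me)$, so it is central. Both $k$ and $1-k$ are injective, because they are injective on the range of each $\sigma(e)$. Put $w=k^{-1}-1$. Then $w\sigma(e)=w_e$.

By (5), $T(x)=uw\sigma(x)$ for $x\in\mathcal F$. For arbitrary $x\in E$, it follows that
$$\big(T(x)-uw\sigma(x)\big)\sigma(f)=0$$
whenever $f$ is a projection of finite trace and $xf$ is bounded. These projections have supremum $1$. So $T(x)=uw\sigma(x)$ on all of $E$.

**Step 4: conclusion.** In the original product of $\mathcal N$, this formula reads $T(x)=uwJ(x)$, where
$$J(x)=z\sigma(x)+(1-z)u^*\sigma(x)u.$$
This map is a Jordan $*$-isomorphism.

In any such representation, $T(e)=(uJ(e))(wJ(e))$ is the polar decomposition of $T(e)$. So $T$ determines $J(e)$, $uJ(e)$ and $wJ(e)$ for every projection $e$ of finite trace. Since $J$ is normal, these determine $J$, $u$ and $w$. ∎

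## 6. Proof of Theorem C

Pass to $\mathcal N_1$, remove the unitary $u$, and identify the two algebras by $\sigma$. We may then assume that
$$\mathcal N=\mathcal M,\qquad Tx=wx,\qquad \nu=\tau(h\,\cdot).$$
Here $h$ is positive, injective and affiliated with the centre, by the Radon–Nikodym theorem for traces. We must show that $w$ and $h$ are scalars.

For a factor this is automatic. In the atomic case $h=1$, and $w$ acts on each minimal projection $e$ as the scalar $\|e\|_E/\|e\|_F$, which does not depend on $e$. Assume from now on that $\mathcal M$ is atomless.

**Step 1: $w=ch^{-\alpha}$ for constants $c>0$ and $\alpha\ge0$.** Since $\varphi$ is monotone and doubling, $\log\varphi(t)/\log t$ has a limit point $\alpha\in[0,\infty)$ as $t\downarrow0$.

Let $(w_1,h_1),(w_2,h_2)\in(0,\infty)^2$ lie in the support of the joint spectral measure of $(w,h)$. Fix $\lambda>1$, and let $z_i\ne0$ be the spectral projection of
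$$(w_i/\lambda,\lambda w_i)\times(h_i/\lambda,\lambda h_i).$$
Put $b=\lambda^2w_1/w_2$ and $d=\lambda^2h_1/h_2$.

For small $t$, choose projections $e_i\le z_i$ with $\tau(e_1)=t$ and $\nu(e_2)=\nu(e_1)$. Then $\tau(e_2)\le dt$, and
$$\varphi(t)=\|we_1\|_F\le\lambda w_1\|e_2\|_F\le b\|we_2\|_F\le b\,\varphi(dt).$$
Iterating this inequality and using monotonicity gives
$$\limsup_{t\downarrow0}\frac{\log\varphi(t)}{\log t}\le-\frac{\log b}{\log d}\quad\text{if }d<1,\qquad
\liminf_{t\downarrow0}\frac{\log\varphi(t)}{\log t}\ge-\frac{\log b}{\log d}\quad\text{if }d>1.$$
In both cases $bd^\alpha\ge1$. Letting $\lambda\downarrow1$ through values with $d\neq1$ gives $w_1h_1^\alpha\ge w_2h_2^\alpha$. By symmetry, equality holds. This proves Step 1.

If $h$ is scalar, we are done. Suppose it is not. We show that $E$ is of Lebesgue type.

**Step 2: an operation that preserves the quasi-norm.** Choose $0<\beta_1<\beta_2<\beta_3<\beta_4$ and projections
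$$e'\le1_{[\beta_1,\beta_2]}(h),\qquad e''\le1_{[\beta_3,\beta_4]}(h)$$
with the same finite $\tau$-trace $\delta>0$, where $3\delta\le\tau(1)$. Put
$$\ell=\tau(1)-2\delta,\qquad k=\beta_2/\beta_3<1,\qquad \Lambda=(\beta_4/\beta_1)^\alpha.$$
Let $\mathcal C$ be the set of positive $x\in\mathcal F$ that are invertible on their support and satisfy $\tau(r(x))\le\ell$.

Suppose $x=f+g\in\mathcal C$, where $f,g\ge0$ and $fg=0$. We claim that there is an orthogonal sum $x'=f'+g'\in\mathcal C$ of positive elements with the following properties.

1. The elements $g'$ and $g$ are $\tau$-equimeasurable, and $\tau(r(f'))\le k\,\tau(r(f))$.
2. If the nonzero spectrum of $f$ lies in $[m_1,m_2]$, then that of $f'$ lies in $[k^{-\alpha}m_1,\Lambda m_2]$.
3. We have $\|x'\|_E=\|x\|_E$. If $\alpha=1/p>0$, then also $\|x'\|_p=\|x\|_p$.

First suppose $\tau(r(f))\le\delta$. Passing to $\tau$-equimeasurable copies, we may assume that $r(f)\le e'$ and $r(g)\le1-e'-e''$. Since $\nu(r(f))\le\beta_2\delta\le\nu(e'')$, there is $f'\ge0$ supported under $e''$ such that $wf'$ and $wf$ are $\nu$-equimeasurable. Put $g'=g$.

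The bounds for $h$ and for $w=ch^{-\alpha}$ on $e'$ and $e''$ give properties 1 and 2. The operators $wx'$ and $wx$ are $\nu$-equimeasurable, so $\|x'\|_E=\|x\|_E$. If $\alpha=1/p$, then $\nu((wx)^p)=c^p\tau(x^p)$, and likewise for $x'$. This gives property 3.

For general $f$, split it into finitely many orthogonal pieces whose supports have trace at most $\delta$, and treat the pieces in turn. Each operation leaves the distribution of the remaining part unchanged. This proves the claim.

**Step 3: the case $\alpha=0$.** Apply Step 2 with $f$ a projection and $g=0$. Then $f'$ is a projection, so $\varphi(t)\le\varphi(kt)$ for $0<t<\ell$. Hence $\varphi$ is constant on $(0,\ell)$.

Since $\ell\ge\tau(1)/3$, the function $\varphi$ is bounded above and away from zero. Thus $E\subset\mathcal M$, and $\|\cdot\|_E$ is equivalent to $\|\cdot\|_\infty$ on $\mathcal F$. By completeness, $\mathcal M_0\subset E$. If $E$ contains some $x\notin\mathcal M_0$, then $\inf_t\mu_t(x)>0$, so $1\in E$. Therefore $E$ is $\mathcal M_0$ or $\mathcal M$.

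**Step 4: the case $\alpha=1/p>0$.** Let $0\ne x\in\mathcal C$ and $m\ge\|x\|_\infty$. Apply Step 2 repeatedly, each time taking for $f$ the part of the current element with spectrum in $(0,m)$.

The spectrum stays in $[0,\Lambda m]$. As long as some nonzero spectrum remains below $m$, its minimum increases by a factor of at least $k^{-\alpha}>1$ at each step. After finitely many steps, the nonzero spectrum lies in $[m,\Lambda m]$. If $t$ is the trace of the final support, then
$$m\varphi(t)\le\|x\|_E\le\Lambda m\varphi(t),\qquad mt^{1/p}\le\|x\|_p\le\Lambda mt^{1/p}.$$

Apply this, with the same $m$, to any $x_1,x_2\in\mathcal C$ with $\|x_1\|_p=\|x_2\|_p=1$. The resulting traces satisfy $t_1\le\Lambda^pt_2$. Since $\varphi$ is doubling, $\|x_1\|_E\le C'\|x_2\|_E$ with $C'$ independent of $x_1$ and $x_2$.

Thus $\|\cdot\|_E$ and $\|\cdot\|_p$ are equivalent on $\mathcal C$. Every positive simple element is an orthogonal sum of at most three members of $\mathcal C$, so they are equivalent on simple elements. By Lemma 2, $E=L^p(\mathcal M,\tau)$. ∎

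## 7. Consequences

**Corollary 8 (operator ideals).** *Let $E,F$ be symmetric quasi-Banach ideals of $B(\mathcal H)$, with $E$ not Euclidean. Every isometry $T:E\to F$ has the form*
$$T(x)=a\,uxv\qquad\text{or}\qquad T(x)=a\,ux^{\mathsf t}v,$$
*where $a>0$, the operators $u,v$ are unitary, and $x^{\mathsf t}$ is the transpose. Such an isometry exists if and only if $E=F$ with proportional quasi-norms.*

*Proof.* Apply Theorem C. The Jordan $*$-automorphisms of $B(\mathcal H)$ are the maps $x\mapsto v^*xv$ and $x\mapsto v^*x^{\mathsf t}v$, and they preserve singular values. ∎

Mityagin [Mi] asked whether a symmetric space on $(0,1)$ other than $L^p$ can be isomorphic, or isometric, to a symmetric space on $(0,\infty)$. The isometric question was answered for Banach spaces in [F1, GH], with additional hypotheses in the noncommutative case.

**Corollary 9 (Mityagin's question).** *Let $\mathcal M$ be atomless with $\tau(1)<\infty$. Suppose that $E$ differs as a set from every $L^p(\mathcal M,\tau)$, $0<p\le\infty$. Then $E$ is not isometric to any symmetric quasi-Banach space over $(\mathcal N,\nu)$ with $\nu(1)=\infty$. The isometries of $E$ onto itself are exactly the maps $x\mapsto uJ(x)$, where $u$ is unitary and $J$ is a trace-preserving Jordan $*$-automorphism.*

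*Proof.* Theorem C gives $\nu(1)=\kappa\tau(1)<\infty$. For an isometry of $E$ onto itself, this forces $\kappa=1$, and then $a=1$. Conversely, the stated maps preserve singular values. ∎

**Corollary 10 (Lorentz spaces).** *Let $\mathcal M$ be atomless, and let $0<p<\infty$, $0<q\le\infty$ and $q\ne p$. Give $L^{p,q}(\mathcal M,\tau)$ its natural quasi-norm $\|t^{1/p}\mu_t(x)\|_{L^q(dt/t)}$. Its isometries onto itself are exactly the maps*
$$x\mapsto a\,uJ(x),\qquad \tau\circ J=a^{-p}\tau,$$
*where $a>0$, $u$ is unitary and $J$ is a Jordan $*$-automorphism.*

*Proof.* This space is not of Lebesgue type, so Theorem C applies. If $\tau\circ J=\kappa\tau$, then $x\mapsto auJ(x)$ is a bijection of $L^{p,q}$ that multiplies the quasi-norm by $a\kappa^{1/p}$. ∎

The case $q=\infty$ recovers the atomless weak $L^p$ theorems of [F2] and [WL], without $\sigma$-finiteness.
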